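\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathbf M}
\newcommand{\nn}{\mathsf n}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\LE}{\operatorname{LE}}
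\title[Singularity of harmonic measures]{Singularity of harmonic measures for all discrete groups of real and complex hyperbolic isometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be a finitely supported probability measure generating a non-elementary discrete group of isometries of a real or complex hyperbolic space. We prove that the entropy of $\mu$ is strictly less than the product of its drift and the critical exponent. Hence the hitting measure is singular with respect to both Lebesgue measure and Patterson--Sullivan measure. In particular, the singularity conjecture of Kaimanovich and Le Prince holds for all real and all complex hyperbolic lattices, in every dimension. The proof uses Fomin's identity for loop-erased walks to bound large minors of the Na\"im current, and requires no separating subgroup.
\end{abstract}

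\maketitle

\section{Introduction}

Let $X$ be the real hyperbolic space $\HH^n_\RR$ or the complex hyperbolic space $\HH^n_\CC$, where $n\geq2$, with base point $o$. Let $\mu$ be a finitely supported probability measure on $\Isom(X)$, and suppose that the group $\Gamma$ generated by its support is discrete and non-elementary. Write $w_k=g_1\cdots g_k$ for the random walk with step law $\mu$, and $|x|=d(o,xo)$ for $x\in\Gamma$. The points $w_ko$ almost surely have a limit in $\partial X$, whose law $\nu$ is the {\em hitting}, or {\em harmonic}, measure; see Kaimanovich \cite{Kai00}. The {\em entropy}, the {\em drift} and the {\em critical exponent} are
$$
h=\lim_{k\to\infty}\frac{H(\mu^{*k})}k,\qquad
\ell=\lim_{k\to\infty}\frac{\EE|w_k|}k,\qquad
\delta=\limsup_{R\to\infty}\frac{\log\#\{x:|x|\leq R\}}R,
$$
where $H$ denotes Shannon entropy. They satisfy the fundamental inequality $h\leq\delta\ell$ of Guivarc'h \cite{Gui80}.

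The singularity conjecture of Kaimanovich--Le Prince \cite{KLP11}, in its form for discrete groups, asserts that $\nu$ is singular with respect to the visual measure $\lambda$. Bogachev \cite{Bog26} proved it for the cocompact lattices of $\Isom(\HH^n_\RR)$ which contain a convex cocompact codimension-one subgroup, when $\supp\mu$ generates $\Gamma$ as a semigroup. We remove all of these hypotheses, include complex hyperbolic space, and show that equality never occurs in the fundamental inequality.

\begin{theorem}\label{thm:main}
Let $X=\HH^n_\RR$ or $\HH^n_\CC$, $n\geq2$. Let $\mu$ be a finitely supported probability measure on $\Isom(X)$ whose support generates, as a group, a non-elementary discrete subgroup $\Gamma$. Then
$$
h<\delta\ell,
$$
and the hitting measure is singular with respect to every $\Gamma$-conformal measure on $\partial X$. In particular, it is singular with respect to Lebesgue measure and to every Patterson--Sullivan measure.
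\end{theorem}

Finite support cannot be omitted, by Furstenberg's discretization \cite{Fur71}. Discreteness is also needed for singularity, by the examples of B\'ar\'any--Pollicott--Simon \cite{BPS12} and Bourgain \cite{Bou12}.

Singularity with respect to $\lambda$ was known for nonuniform lattices from the work of Guivarc'h--Le Jan \cite{GLJ93}, Gekhtman--Tiozzo \cite{GT} and Randecker--Tiozzo \cite{RT21}, and in infinite covolume from Kim--Zimmer \cite{KZ2}. Cocompact Fuchsian groups were settled by B\'enard \cite{Benard26} and, independently, by Kosenko--Tiozzo \cite{KT}. Bogachev's theorem covers dimension three, cubulated lattices, and lattices with a closed totally geodesic hypersurface. It is not known whether every cocompact real hyperbolic lattice has a subgroup of the kind he requires; arithmetic lattices of the second type and trialitarian lattices are among the open cases. The following consequence does not depend on that question.

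\begin{corollary}\label{cor:real}
Let $\Gamma<\Isom(\HH^n_\RR)$, $n\geq2$, be any lattice. Then $\nu\perp\lambda$ for every finitely supported probability measure whose support generates $\Gamma$.
\end{corollary}

Cocompact complex hyperbolic lattices are not cubulated, by Delzant--Gromov \cite{DG05}. To our knowledge, the conjecture was not known for any of them.

\begin{corollary}\label{cor:complex}
Let $\Gamma<\Isom(\HH^n_\CC)$, $n\geq2$, be any lattice. Then $\nu\perp\lambda$ for every finitely supported probability measure whose support generates $\Gamma$.
\end{corollary}

In infinite covolume the limit set is often Lebesgue null, and the natural comparison is with Patterson--Sullivan measure. Here singularity was proved by Gekhtman--Tiozzo \cite{GT} for geometrically finite groups with cusps, and by Kim--Zimmer \cite{KZ1} for finitely generated Kleinian groups which are not convex cocompact. Theorem~\ref{thm:main} includes all convex cocompact groups, for instance quasi-Fuchsian groups. It is a geometric counterpart of the strict inequality of Gou\"ezel--Math\'eus--Maucourant \cite{GMM18} for word metrics, and it gives a dimension drop.

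\begin{corollary}\label{cor:dimension}
In the setting of Theorem~\ref{thm:main}, the measure $\nu$ is carried by a set whose Hausdorff dimension in the visual metric is strictly less than $\delta$.
\end{corollary}

We do not prove the conjecture for cocompact quaternionic or octonionic lattices, or for lattices of higher rank; see Remark~\ref{rem:limit}.

\subsection*{Line of argument and organization}
As in Kosenko--Tiozzo \cite{KT} and Bogachev \cite{Bog26}, we first show that if the theorem fails, then the Na\"im current $J$ of the walk is proportional to an explicit geometric current. Those papers go on to factor $J$ through a wall on which a subgroup acts cocompactly. We study the $m\times m$ minors of $J$ instead. By an identity of Fomin \cite{Fom01}, such a minor only sees families of $m$ paths with disjoint loop erasures. Since $\Gamma$ is discrete, few of these paths can take a short route. Since the steps are bounded, the others need many steps, which is very unlikely; the same mechanism underlies the proof of Ancona inequalities in Gou\"ezel \cite{Gouezel15}. Thus large minors of $J$ are extremely small. We show that those of the geometric current are larger.

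Section~\ref{sec:boundary} constructs and identifies $J$, and Section~\ref{sec:green} bounds its minors. Section~\ref{sec:axis} treats the case $\delta<\dim_\RR X$ by a Taylor expansion at a loxodromic fixed point. This covers every group acting on $\HH^n_\RR$. The remaining case, $X=\HH^n_\CC$ with $\delta=2n$, is exactly borderline for that argument. It is handled in Section~\ref{sec:complex}, where Fourier analysis on the Heisenberg group gains a logarithm by using many scales at once. Section~\ref{sec:proofs} completes the proofs.

\section{Boundary measures and the Na\"im current}\label{sec:boundary}

Normalize the maximal sectional curvature of $X$ to be $-1$, and put $d=n-1$. The letters $c,C$ denote positive constants which may change from line to line. Let $\check\mu(g)=\mu(g^{-1})$. This measure has the same entropy and drift as $\mu$, and we denote its hitting measure by $\check\nu$.

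Averaging $\mu$ with the Dirac mass at the identity halves $h$ and $\ell$ and does not change $\nu$. We may therefore assume that $\mu(e)>0$. Since $\Gamma$ is nonamenable, Kesten's criterion \cite{Kesten} applied to $\check\mu*\mu$ shows that the Markov operator has norm $\rho<1$ on $\ell^2(\Gamma)$. In particular, $\mu^{*k}(x)\leq\rho^k$.

Write $\eta=\lim w_ko$. The measure $\nu$ has no atoms, and $(\partial X,\nu)$ is the Poisson boundary of the walk; see Kaimanovich \cite{Kai00}. By Kaimanovich--Vershik \cite{KV83}, it follows that
\begin{equation}\label{eq:furstenberg}
h=\EE\log\frac{d(g_1\nu)}{d\nu}(\eta).
\end{equation}

We recall some Patterson--Sullivan theory from Roblin \cite[Chapter~1]{Rob03}. Let $(\cdot\mid\cdot)$ denote the Gromov product, extended continuously to $\overline X=X\cup\partial X$. A probability measure $\sigma$ on $\partial X$ is {\em $\Gamma$-conformal of dimension $\alpha$} if
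$$
\frac{d(x\sigma)}{d\sigma}(\eta)=e^{\alpha b_\eta(x)}\quad(x\in\Gamma),
\qquad\text{where }b_\eta(x)=|x|-2(o\mid\eta)_{xo}.
$$
Necessarily $\alpha\geq\delta>0$, and such a measure exists for $\alpha=\delta$. The shadows $\mathcal O_s(x)=\{\eta:(o\mid\eta)_{xo}\leq s\}$ satisfy
\begin{equation}\label{eq:shadow}
\sigma(\mathcal O_s(x))\leq e^{-\alpha(|x|-2s)}.
\end{equation}
By the shadow lemma, $\sigma(\mathcal O_{s_0}(x))\geq ce^{-\alpha|x|}$ for a fixed large $s_0$. The shadows $\mathcal O_{s_0}(x)$ with $|x|$ in an interval of bounded length have bounded overlap, so
\begin{equation}\label{eq:count}
\#\{x:|x|\leq R\}\leq Ce^{\delta R}.
\end{equation}
Suppose that $\alpha=\delta$ and $\sum_xe^{-\delta|x|}=\infty$. The Hopf--Tsuji--Sullivan theorem \cite[Theorem~1.7]{Rob03} then says that $\sigma$ has no atoms and that $\Gamma$ acts ergodically on $(\partial X\times\partial X,\sigma\otimes\sigma)$.

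\subsection*{Horospherical coordinates}
Choose a point $\infty\in\partial X$ and identify its complement with a nilpotent group $N$, whose identity we write as $0$. In the real case, $N=\RR^d$ with the Euclidean norm, and we put $Q=d$. In the complex case, $N=\CC^d\times\RR$ with
$$
(z,u)(z',u')=(z+z',u+u'+2\operatorname{Im}z\cdot\overline{z'}),\qquad
\|(z,u)\|=(|z|^4+u^2)^{1/4},
$$
and we put $Q=2n$. The dilation $D_s$, given by $z\mapsto sz$ or $(z,u)\mapsto(sz,s^2u)$, multiplies the metric $\varrho(\xi,\eta)=\|\xi^{-1}\eta\|$ by $s$ and Haar measure by $s^Q$. Let $B_L=\{\|\xi\|<L\}$.

The measure $\lambda$ is conformal of dimension $Q$, so $\delta\leq Q$. Fix a conformal measure $\sigma$ of dimension $\delta$, taking $\sigma=\lambda$ when $\delta=Q$. The $\Gamma$-invariant current $e^{2\delta(\xi\mid\eta)_o}\,d\sigma(\xi)\,d\sigma(\eta)$ is given on $N\times N$ by
$$
d\mathcal B(\xi,\eta)=\varrho(\xi,\eta)^{-2\delta}\,d\tilde\sigma(\xi)\,d\tilde\sigma(\eta),
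$$
where $\tilde\sigma$ has a positive continuous density with respect to $\sigma|_N$. An element of $\Gamma$ which acts on $N$ as a similarity of ratio $\kappa$ multiplies the $\tilde\sigma$-measure of sets by $\kappa^\delta$. When $\delta=Q$, the measure $\tilde\sigma$ is a Haar measure and $\mathcal B$ is the Liouville current.

Left translations and dilations generate a group acting simply transitively on $X$. This identifies $X$ with $N\times(0,\infty)$, and we write $xo=(\nn(x),y(x))$. The function $-\log y$ is a Busemann function at $\infty$. By homogeneity and finite support, if $x^{-1}x'$ or its inverse lies in $\supp\mu$, then
\begin{equation}\label{eq:step}
C^{-1}y(x)\leq y(x')\leq Cy(x),\qquad \varrho(\nn(x),\nn(x'))\leq Cy(x).
\end{equation}
Discreteness and a comparison of volumes give
\begin{equation}\label{eq:layer}
\#\{x:\|\nn(x)\|\leq A,\ s\leq y(x)\leq 2s\}\leq C(1+A/s)^Q.
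\end{equation}

\begin{lemma}\label{lem:tails}
For some $c_0>0$, the random variables
$$
\sup_{k\geq0}\,(c_0k-|w_k|)\qquad\text{and}\qquad\sup_{k\geq0}\,(z\mid w_ko)_o
$$
have exponentially decaying tails, uniformly in $z\in\overline X$.
\end{lemma}

\begin{proof}
By \eqref{eq:count}, $\PP(|w_k|\leq c_0k)\leq C\rho^ke^{\delta c_0k}$, which decays exponentially if $c_0$ is small. Summing over $k>s/c_0$ proves the first assertion.

Let $q(s)$ be the supremum over $z$ of the probability that the second variable exceeds $s$. Suppose that $q(s)$ does not tend to zero. Then there is a convergent sequence $z_j\to z$ such that, with positive probability, $\sup_k(z_j\mid w_ko)_o>j$ for infinitely many $j$. On this event $\eta=z$, although $\nu$ has no atoms. So $q(A)\leq1/2$ for some $A$.

Put $L_0=\max_{g\in\supp\mu}|g|$, and stop the walk at the first position $x$ with $(z\mid xo)_o>s$. Then $(z\mid xo)_o\leq s+L_0$. The inequality $(z\mid\cdot)_{xo}\geq(z\mid\cdot)_o-(z\mid xo)_o$ and the strong Markov property give $q(s+L_0+A)\leq q(s)/2$.
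\end{proof}

Under further hypotheses on $\Gamma$ and $\mu$, the next lemma is due to Blach\`ere--Ha\"issinsky--Mathieu \cite{BHM11}; see also \cite{GMM18,GT}. The proof below avoids Ancona inequalities, which are not available for a general discrete group.

\begin{lemma}\label{lem:ac}
If $h\geq\delta\ell$, then $\nu\ll\sigma$, $\check\nu\ll\sigma$, and $\sum_xe^{-\delta|x|}=\infty$.
\end{lemma}

\begin{proof}
Let $\tau$ be the first time that $|w_k|\geq R$. It is integrable by Lemma~\ref{lem:tails}. The law $\mu_R$ of $w_\tau$ is supported on $S_R=\{x:R\leq|x|\leq R+L_0\}$. Consider the two sequences $b_\eta(w_k)$ and $\log\frac{d(w_k\nu)}{d\nu}(\eta)$. Their increments are stationary and integrable. The $k$th increment depends only on $g_k,g_{k+1},\ldots$, so it is independent of the event $\{\tau\geq k\}$, and Wald's identity applies.

By Lemma~\ref{lem:tails} and the Markov property, the expectation of $(o\mid\eta)_{w_ko}$ is bounded uniformly in $k$, and the same bound holds at time $\tau$. Hence the increments of the first sequence have mean $\ell$, and $\ell\,\EE\tau\geq R-C$. The increments of the second have mean $h$, by \eqref{eq:furstenberg}. Since $\nu=\sum_x\mu_R(x)\,x\nu$, we have $d(x\nu)/d\nu\leq1/\mu_R(x)$. Therefore
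\begin{equation}\label{eq:shell}
H(\mu_R)\geq h\,\EE\tau\geq\delta R-C.
\end{equation}
In particular $\#S_R\geq ce^{\delta R}$, and the series diverges.

Let $K\subset\partial X$ be compact with $\sigma(K)=0$, and let $0<\eps<1$. If $O$ is a small open neighborhood of $K$ in $\overline X$ and $R$ is large, the shadows $\mathcal O_{s_0}(x)$ with $x\in S_R$ and $xo\in O$ lie in a set of $\sigma$-measure at most $\eps$. So there are at most $C\eps e^{\delta R}$ such $x$. If $p_R$ is their total $\mu_R$-mass, then $H(\mu_R)\leq\delta R+C+p_R\log\eps$. By \eqref{eq:shell}, $\nu(K)\leq\liminf_Rp_R\leq C/\log(1/\eps)$. Thus $\nu(K)=0$. The same proof applies to $\check\mu$.
\end{proof}

\subsection*{The measure on bi-infinite paths}
A {\em path} is a finite or infinite sequence $\omega=(x_k)$ in $\Gamma$ with $x_{k-1}^{-1}x_k\in\supp\mu$. For $v:\Gamma\to[0,\infty)$, put $v[\omega]=\sum_kv(x_k)$. Let $\PP_x$ be the law of the bi-infinite path with $x_0=x$ and independent increments of law $\mu$. Its backward and forward limits $(\xi,\eta)$ have law $x\check\nu\otimes x\nu$. Almost surely they are distinct points of $N$, so $y(x_k)\to0$ as $k\to\pm\infty$.

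The measure $\sum_x\PP_x$ is invariant under the time shift, and we let $\MM$ be the quotient measure on paths modulo shift. Concretely, given a shift-invariant set of paths, mark one time on each of them by a measurable shift-equivariant rule, and restrict $\sum_x\PP_x$ to the paths whose marked time is $0$. By shift invariance, the result does not depend on the rule.

Define the {\em Na\"im current} $J$ as the image of $\MM$ under $\omega\mapsto(\xi,\eta)$. This construction is classical; compare Kaimanovich \cite{Kai94} and Sznitman \cite{Szn10}. The measure $J$ is nonzero and $\Gamma$-invariant, and $J\leq\sum_xx\check\nu\otimes x\nu$. We do not need its expression in terms of the Na\"im kernel.

\begin{lemma}\label{lem:moment}
Put $y_\eps=\min(1,y/\eps)$. There are $\theta\in(0,1)$ and $C$ such that, for $0<\eps\leq r\leq1$,
$$
\int_{\xi\in B_1,\ \varrho(\xi,\eta)\geq r}e^{\theta y_\eps[\omega]}\,d\MM(\omega)\leq Cr^{-Q}(r/\eps)^C.
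$$
\end{lemma}

\begin{proof}
We have $\log(y(x_k)/y(x_0))=2(\infty\mid x_ko)_{x_0o}-d(x_0o,x_ko)$. By Lemma~\ref{lem:tails} for $\mu$ and $\check\mu$, the variable
$$
Z=1+\sup_{k\in\ZZ}\Bigl(\log\frac{y(x_k)}{y(x_0)}+c_0|k|\Bigr)
$$
has an exponential tail under $\PP_x$, uniformly in $x$. Summing a geometric series gives, for every $s>0$,
\begin{equation}\label{eq:occupation}
y_s[\omega]\leq C\bigl(Z+\log_+(y(x_0)/s)\bigr).
\end{equation}

Mark the first time at which $y>r$. If there is no such time, mark the first time at which $y$ is maximal. Suppose that the marked time is $0$, and put $x=x_0$. Then $y(x)\leq Cr$. In both cases $y(x_k)\leq y(x)$ for $k\leq0$, so \eqref{eq:step} and \eqref{eq:occupation} with $s=y(x)$ give $\varrho(\xi,\nn(x))\leq Cy(x)Z$. In the first case $r\leq y(x)$. In the second, the same argument gives $r\leq\varrho(\xi,\eta)\leq Cy(x)Z$. Hence, on the domain of integration,
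$$
Z\geq cA(x),\qquad\text{where }A(x)=\frac{r+(\|\nn(x)\|-1)_+}{y(x)}.
$$
For small $\theta$, estimate \eqref{eq:occupation} and Cauchy--Schwarz bound the contribution of $x$ by $C(r/\eps)^Ce^{-cA(x)}$. By \eqref{eq:layer}, the sum of $e^{-cA(x)}$ over the layer $2^{-j}r\leq y(x)\leq2^{1-j}r$ is at most $C(2^j/r)^Qe^{-c2^j}$. Summing over $j\geq-C$ finishes the proof.
\end{proof}

The following identification is modeled on Kosenko--Tiozzo \cite[Lemma~4]{KT}.

\begin{proposition}\label{prop:identify}
If $h\geq\delta\ell$, then $J=c\mathcal B$ for some $0<c<\infty$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:ac}, $J\ll\mathcal B$ and $\mathcal B$ is ergodic. The density $dJ/d\mathcal B$ is invariant, hence constant. It is positive since $J\neq0$. It is finite by Lemma~\ref{lem:moment}, applied in coordinates for which $0\in\supp\sigma$.
\end{proof}

\section{The Green kernel and boundary determinants}\label{sec:green}

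The weight of a finite path is $\wt(\omega)=\prod_k\mu(x_{k-1}^{-1}x_k)$. The Green kernel $G(x,x')$ is the total weight of the paths from $x$ to $x'$. Let $\LE(\omega)$ be the chronological loop erasure of $\omega$. It is a self-avoiding path with the same endpoints, all of whose vertices lie on $\omega$. The next lemma is a consequence of Fomin's identity \cite{Fom01}; we include a short proof.

\begin{lemma}\label{lem:fomin}
For $x_1,\ldots,x_m,x'_1,\ldots,x'_m\in\Gamma$,
$$
\bigl|\det G(x_i,x'_j)\bigr|\leq\sum_{\iota\in\mathfrak S_m}\ \sum_{\omega_1,\ldots,\omega_m}\ \prod_i\wt(\omega_i),
$$
where $\omega_i$ runs over the paths from $x_i$ to $x'_{\iota(i)}$, subject to the condition that the paths $\LE(\omega_i)$ are pairwise disjoint.
\end{lemma}

\begin{proof}
For finite $D\subset\Gamma$, let $G_D$ count only the paths contained in $D$. Suppose that $x=x_1\in D$, and put $D'=D\setminus\{x\}$. Then
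$$
\begin{aligned}
G_D(a,b)&=G_{D'}(a,b)+G_D(a,x)G_D(x,b)/G_D(x,x),\\
G_D(x,b)&=G_D(x,x)\Bigl(1_{b=x}+\sum_g\mu(g)G_{D'}(xg,b)\Bigr).
\end{aligned}
$$
The first identity lets us replace $G_D$ by $G_{D'}$ in rows $2,\ldots,m$ without changing the determinant. Expand the first row by the second identity, and repeat with $(D',xg)$ in place of $(D,x)$. The process terminates. It is the decomposition of a path from $x_1$ along its loop erasure, and it gives
$$
\det G_D(x_i,x'_j)=\sum_l(-1)^{l+1}\sum_{\omega:\,x_1\to x'_l\text{ in }D}\wt(\omega)\det\bigl(G_{D\setminus\LE(\omega)}(x_i,x'_j)\bigr)_{i\neq1,\,j\neq l}.
$$
Induction on $m$ proves the inequality for every $G_D$. Now let $D$ increase to $\Gamma$.
\end{proof}

Let $U,V\subset N$ be Borel sets with $J(U\times V)<\infty$. On $U^m\times V^m$ define the signed measure
$$
dJ_m=\sum_{\iota\in\mathfrak S_m}\sgn(\iota)\prod_idJ(\xi_i,\eta_{\iota(i)}).
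$$
If $J=c\mathcal B$, its density with respect to $\tilde\sigma^{\otimes2m}$ is $c^m\det(\varrho(\xi_i,\eta_j)^{-2\delta})$.

\begin{proposition}\label{prop:minor}
Let $v=v_1+v_2$, where $v_1,v_2:\Gamma\to[0,\infty)$ and $v_1$ has finite support. Let $f$ be a bounded Borel function on $U\times V$ such that $f(\xi,\eta)\leq v[\omega]$ for every path $\omega$ from $\xi\in U$ to $\eta\in V$. Put $W_f=\min_\iota\sum_if(\xi_i,\eta_{\iota(i)})$. Then
$$
\int_{U^m\times V^m}e^{W_f}\,d|J_m|\leq m!\,\exp\Bigl(\sum_{x\in\Gamma}v_1(x)\Bigr)\Bigl(\int_{\xi\in U,\ \eta\in V}e^{v_2[\omega]}\,d\MM\Bigr)^m.
$$
\end{proposition}

\begin{proof}
Let $F\supset\supp v_1$ be finite, and let $J^F$ be the part of $J$ coming from paths which visit $F$. Cut such a path at its first visit $x$ and its last visit $x'$ to $F$. By the Markov property, for given $x,x'$ the measure $\MM$ is a product of three factors. These are the law of the past from $x$, restricted to avoid $F$; the weight on finite paths from $x$ to $x'$; and the law of the future from $x'$, restricted to avoid $F$. Let $\alpha_x$ and $\beta_{x'}$ be the boundary images of the first and third factors. Then $J^F=\sum_{x,x'\in F}G(x,x')\,\alpha_x\otimes\beta_{x'}$, and so
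$$
dJ^F_m=\sum_{(x_i),(x'_j)\in F^m}\det G(x_i,x'_j)\prod_id\alpha_{x_i}(\xi_i)\prod_jd\beta_{x'_j}(\eta_j).
$$

Apply Lemma~\ref{lem:fomin} and reattach the pasts and futures. Since $W_f$ is symmetric in the $\eta_j$, the integral of $e^{W_f}$ against $|J^F_m|$ is at most $m!$ times its integral against $\MM^{\otimes m}$, taken over the tuples $(\omega_i)$ of paths from $U$ to $V$ which visit $F$ and whose middle parts have disjoint loop erasures. For such a tuple, let $\omega'_i$ be obtained from $\omega_i$ by erasing the loops of the middle part. The paths $\omega'_i$ together visit each point of $F$ at most once. Hence
$$
W_f\leq\sum_iv[\omega'_i]\leq\sum_xv_1(x)+\sum_iv_2[\omega_i].
$$
This proves the bound for $J^F_m$. As $F$ increases to $\Gamma$, we have $J^F\to J$ in total variation on $U\times V$, and the bound passes to $J_m$.
\end{proof}

We apply this in two situations: along a loxodromic axis, and below a horosphere.

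\begin{lemma}\label{lem:axis-upper}
Suppose that $\gamma\in\Gamma$ fixes $0$ and $\infty$ and acts on $N$ with ratio $\kappa<1$. Let $V\subset N\setminus B_2$ be Borel, and let $a>\max(1,\delta)$. There are $c,C$ such that, for all $m\geq1$ and $s\geq1$,
$$
\limsup_{j\to\infty}\frac1j\log|J_m|\bigl((\gamma^jB_1)^m\times V^m\bigr)\leq-cms+C(s^a+m).
$$
\end{lemma}

\begin{proof}
Put $M(x)=\max(\|\nn(x)\|,y(x))$. By \eqref{eq:step}, a step from $x$ changes $\log M$ by at most $Cy(x)/M(x)\leq C$. Along a path from $\gamma^jB_1$ to $V$, the function $\log M$ crosses the interval $[j\log\kappa,0]$. Therefore $v[\omega]\geq csj$, where
$$
v=s\,\frac yM\,1_{\mathcal D},\qquad\mathcal D=\{x:j\log\kappa-C\leq\log M(x)\leq C\}.
$$
Let $v_1=v1_{v>\theta}$ and $v_2=v1_{v\leq\theta}$.

If $y(x)/M(x)\geq e^{-i}$, then $xo$ is within distance $i+C$ of the point $(0,M(x))$ on the axis of $\gamma$. This axis stays within bounded distance of $\langle\gamma\rangle o$. By \eqref{eq:count}, there are at most $Cje^{\delta i}$ such $x$ in $\mathcal D$, so
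$$
\sum_xv_1(x)\leq Cjs\sum_{0\leq i\leq1+\log(s/\theta)}e^{(a-1)i}\leq Cjs^a.
$$
Moreover, $v_2\leq\theta y_\eps$ with $\eps=c\kappa^j/s$. Proposition~\ref{prop:minor} and Lemma~\ref{lem:moment} with $r=1$ now give
$$
|J_m|\bigl((\gamma^jB_1)^m\times V^m\bigr)\leq m!\,e^{-cmsj+Cjs^a}(Cs\kappa^{-j})^{Cm}.\qedhere
$$
\end{proof}

\begin{lemma}\label{lem:box-upper}
Suppose that $Q>1$. For every $t\geq1$ there is $C_t$ such that, whenever $L\geq1$ and the Borel sets $U,V\subset B_1$ satisfy $\varrho(U,V)\geq1/L$,
$$
\int_{U^m\times V^m}e^{tLW_\varrho}\,d|J_m|\leq m!\,e^{C_tL^Q}(C_tL^Q)^m\qquad(m\geq1).
$$
\end{lemma}

\begin{proof}
Let $\mathcal D=\{x:\|\nn(x)\|\leq2,\ y(x)\leq1\}$. There is $C_1\geq1$ such that every path from $\xi\in B_1$ to $\eta\in B_1$ satisfies $\varrho(\xi,\eta)\leq C_1(y1_{\mathcal D})[\omega]$. If the path stays in $\mathcal D$, this follows from \eqref{eq:step}. Otherwise \eqref{eq:step}, applied up to the first exit from $\mathcal D$, gives $(y1_{\mathcal D})[\omega]\geq c$, while $\varrho(\xi,\eta)\leq2$.

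Take $v=C_1tLy1_{\mathcal D}$, $v_1=v1_{v>\theta}$ and $v_2=v1_{v\leq\theta}$, and put $\eps=\theta/(C_1tL)$. Then $v_2\leq\theta y_\eps$, and \eqref{eq:layer} gives $\sum_xv_1(x)\leq CtL\eps^{1-Q}\leq C_tL^Q$. Apply Proposition~\ref{prop:minor} and Lemma~\ref{lem:moment} with $r=1/L$.
\end{proof}

\section{Conformal currents along a loxodromic axis}\label{sec:axis}

In this section $\delta<\dim_\RR X$. Put $\Phi(\eta)=\|\eta\|^{-2\delta}$ on $N\setminus\{0\}$. The right-invariant differential operators on $N$ with complex coefficients are graded by the dilations. Let $\mathcal U_k$ be the span of those of degree at most $k$, and put $m(k)=\dim\mathcal U_k\Phi$. The following lemma plays the part of the injectivity lemma of Bogachev \cite[Lemma~5.1]{Bog26}.

\begin{lemma}\label{lem:growth}
There is $b>\max(0,\delta-1)$ such that $m(k)\geq ck^b$ for all $k$.
\end{lemma}

\begin{proof}
In the complex case write $A=|z|^2+iu$, so that $\Phi=A^{-\delta/2}\bar A^{-\delta/2}$.

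Suppose first that $\delta\leq Q/2-1$. In the real case, combine pairs of coordinates into $b=\lfloor d/2\rfloor$ complex coordinates $z_j$. For a multi-index $\alpha$, the derivative $\partial_z^\alpha\Phi$ is a nonzero multiple of $\bar z^\alpha\|\cdot\|^{-2|\alpha|}\Phi$. In the complex case put $b=d$. The right-invariant fields $Z_j=\partial_{z_j}-i\bar z_j\partial_u$ satisfy $Z_jA=2\bar z_j$ and $Z_j\bar A=0$, so $Z^\alpha\Phi$ is a nonzero multiple of $\bar z^\alpha A^{-|\alpha|}\Phi$. In both cases these functions are linearly independent, and $b\geq\delta$.

Suppose now that $\delta>Q/2-1$. We claim that no nonzero right-invariant operator $D$ annihilates $\Phi$. This gives the lemma with $b=\dim N=\dim_\RR X-1$.

If $D\Phi=0$, we may take $D$ homogeneous. Average $D^*D$ over the rotation group $\mathrm O(d)$ or $\mathrm U(d)$. The result $D'$ is homogeneous, commutes with rotations and annihilates $\Phi$. It is nonzero because $\langle D^*Df,f\rangle=\|Df\|_2^2$ for test functions $f$. In the real case, $D'$ is a multiple of a power of the Laplacian. This is impossible, since $\Delta\|\cdot\|^{-2s}=2s(2s+2-d)\|\cdot\|^{-2s-2}\neq0$ for $s\geq\delta$.

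In the complex case, the rotation-invariant operators are the polynomials in $\partial_u$ and the sub-Laplacian $\Delta$. So $D'$ is a multiple of a product of operators $\partial_u$ and $\Delta+i\alpha\partial_u$ with $\alpha\in\CC$. On functions of $A$ and $\bar A$, with a suitable normalization,
$$
\Delta=2(A+\bar A)\partial_A\partial_{\bar A}+d\,(\partial_A+\partial_{\bar A}),\qquad i\partial_u=\partial_{\bar A}-\partial_A.
$$
The functions $e_{p,q}=(-\partial_A)^p(-\partial_{\bar A})^q\Phi$, $p,q\geq0$, are linearly independent. They satisfy $i\partial_ue_{p,q}=e_{p+1,q}-e_{p,q+1}$ and
$$
(\Delta+i\alpha\partial_u)e_{p,q}=(\delta+2q-d+\alpha)e_{p+1,q}+(\delta+2p-d-\alpha)e_{p,q+1}.
$$
Consider a nonzero combination of the $e_{p,q}$ with $p+q$ fixed, and let $p_0$ and $q_0$ be the least values of $p$ and $q$ occurring in it. Its extreme terms show that it is not annihilated by $\partial_u$. If it is annihilated by $\Delta+i\alpha\partial_u$, they give $\delta+2q_0-d+\alpha=0$ and $\delta+2p_0-d-\alpha=0$. Then $\delta\leq d=Q/2-1$, contrary to our assumption. Hence $D'\Phi\neq0$, and the claim follows.
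\end{proof}

\begin{proposition}\label{prop:subcritical}
If $\delta<\dim_\RR X$ and the limit set $\Lambda$ of $\Gamma$ is Zariski dense in the real algebraic variety $\partial X$, then $J$ is not a positive multiple of $\mathcal B$.
\end{proposition}

\begin{proof}
Suppose that $J=c\mathcal B$. Choose a loxodromic $\gamma\in\Gamma$, and coordinates in which its attracting and repelling fixed points are $0$ and $\infty$. It acts on $N$ as $D_\kappa R$, where $\kappa<1$ and $R$ lies in a compact group of isometric automorphisms commuting with the dilations. Let $V\subset N\setminus B_2$ be a bounded open set meeting $\Lambda$.

Fix $k$ and put $m=m(k)$. Expand $\xi\mapsto\Phi(\xi^{-1}\eta)$ at $0$ up to weighted degree $k$. The Taylor coefficients, as functions of $\eta$, span $\mathcal U_k\Phi$, and coefficients of different degrees have different homogeneity. Writing each homogeneous part as a tensor of minimal rank, we obtain
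$$
\varrho(\xi,\eta)^{-2\delta}=\sum_{l=1}^mp_l(\xi)q_l(\eta)+O(\|\xi\|^{k+1})\qquad(\eta\in V).
$$
Here the $p_l$ are linearly independent homogeneous polynomials of degrees $k_l\leq k$, and the $q_l$ form a basis of $\mathcal U_k\Phi$. Each $q_l/\Phi$ is a rational function.

Finitely many translates of any nonempty open subset of $\Lambda$ cover $\Lambda$. Since $\partial X$ is irreducible, such a subset is Zariski dense. Thus the $p_l$ are linearly independent on $\Lambda\cap B_1$, and the $q_l$ are linearly independent on $\Lambda\cap V$. As $\Lambda\subset\supp\sigma$, the matrices $\mathsf P=(p_l(\xi_i))_{i,l}$ and $\mathsf Q=(q_l(\eta_i))_{l,i}$ are invertible on a subset of $B_1^m\times V^m$ of positive $\tilde\sigma^{\otimes2m}$-measure.

Let $j\to\infty$ along a sequence for which $R^j$ tends to the identity. At each point of that subset,
$$
\bigl(\varrho(\gamma^j\xi_i,\eta_{i'})^{-2\delta}\bigr)_{i,i'}=(\mathsf P+o(1))\operatorname{diag}(\kappa^{jk_l})\,\mathsf Q+O(\kappa^{j(k+1)}).
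$$
The error term is small compared with every diagonal entry, so the determinant is asymptotic to $\kappa^{j\sum k_l}\det\mathsf P\det\mathsf Q$. By Fatou's lemma and the scaling of $\tilde\sigma$, there is $c_k>0$ such that, for large $j$ in our sequence,
$$
|J_m|\bigl((\gamma^jB_1)^m\times V^m\bigr)\geq c_k\,\kappa^{j(k+\delta)m}.
$$

Let $a>\max(1,\delta)$. Lemma~\ref{lem:axis-upper} now gives $ms\leq C(s^a+km)$ for all $s,k\geq1$, with $C\geq1$ independent of $s$ and $k$. Taking $s=2Ck$, we get $m(k)=O(k^{a-1})$. For $a$ close to $\max(1,\delta)$ this contradicts Lemma~\ref{lem:growth}.
\end{proof}

\section{The Liouville current of complex hyperbolic space}\label{sec:complex}

In this section $X=\HH^n_\CC$ and $\delta=Q=2n$, so $\mathcal B$ is proportional to $\varrho^{-2Q}\,d\xi\,d\eta$. For a bounded operator $T$, put $\mathcal E(T)=\Tr\log(I+T^*T)\in[0,\infty]$. This is an increasing function of the singular values, so it does not increase under compression.

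Write $z=a+ib$ with $a,b\in\RR^d$, and define
$$
U=\{a_1\in[-\tfrac32,-\tfrac12]+4\ZZ\},\qquad V=\{a_1\in[\tfrac12,\tfrac32]+4\ZZ\}.
$$
These subsets of $N$ satisfy $\varrho(U,V)\geq1$. For an integer $S\geq1$, the function $\phi=\operatorname{dist}(a_1,8S\ZZ)$ is bounded and $1$-Lipschitz on $N$. Given $t\geq1$, let $T$ be the bounded operator on $L^2(N)$ with kernel
$$
T(\xi,\eta)=1_U(\xi)1_V(\eta)\,e^{t(\phi(\eta)-\phi(\xi))}\varrho(\xi,\eta)^{-2Q},
$$
and let $T_L=1_{B_L}T1_{B_L}$. We estimate $\mathcal E(T_L)$ from both sides.

\begin{lemma}\label{lem:energy-upper}
If $J=c\mathcal B$ with $c>0$, then $\mathcal E(T_L)\leq C_tL^Q$ for all $L\geq1$, where $C_t$ does not depend on $S$.
\end{lemma}

\begin{proof}
Let $\Phi_0$ be a smooth function on $N$ equal to $\|\cdot\|^{-2Q}$ outside $B_1$. It belongs to a left-invariant $L^2$-Sobolev space of order so high that point evaluations are bounded. Hence $\Phi_0(\xi^{-1}\eta)$ is the inner product of a vector depending on $\xi$ and a vector depending on $\eta$, both of constant norm. Gram's inequality gives $|\det(\varrho(\xi_i,\eta_j)^{-2Q})|\leq C^m$ on $U^m\times V^m$. Since $\sum_j\phi(\eta_j)-\sum_i\phi(\xi_i)\leq W_\varrho$, it follows that
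$$
|\det T(\xi_i,\eta_j)|^2\leq C^me^{2tW_\varrho}\bigl|\det(\varrho(\xi_i,\eta_j)^{-2Q})\bigr|.
$$
The Liouville current is invariant under $D_{1/L}$, so we can integrate the right-hand side over $(U\cap B_L)^m\times(V\cap B_L)^m$ using Lemma~\ref{lem:box-upper}. The operator $T_L$ is Hilbert--Schmidt, and the Fredholm expansion gives
$$
\begin{aligned}
\det(I+T_L^*T_L)&=\sum_{m\geq0}\frac1{(m!)^2}\int_{B_L^{2m}}|\det T(\xi_i,\eta_j)|^2\\
&\leq e^{C_tL^Q}\sum_{m\geq0}\frac{(C_tL^Q)^m}{m!}=e^{2C_tL^Q}.\qedhere
\end{aligned}
$$
\end{proof}

\subsection*{The harmonic oscillator}
Let $\mathsf h_j$, $j\geq0$, be the orthonormal Hermite functions, for which the operator $-\partial_x^2+x^2/4-1/2$ has eigenvalue $j$. For $0<q<1$ and $s=(1+q)/(1-q)$, Mehler's formula reads
$$
M_q(x,x'):=\sum_jq^j\mathsf h_j(x)\mathsf h_j(x')=\frac1{\sqrt{2\pi(1-q^2)}}\exp\Bigl(-\frac{s(x-x')^2}8-\frac{(x+x')^2}{8s}\Bigr).
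$$
For an integer $\beta\geq1$, the Green function of $-\partial_x^2+x^2/4-1/2+\beta$ is $R_\beta=\int_0^1M_q\,q^{\beta-1}\,dq$. It is the product of the solutions decaying at the two ends, divided by their Wronskian. These solutions are parabolic cylinder functions, and the formulas in \cite[\S12.2 and \S12.5]{DLMF} give, for $x,x'>0$,
\begin{equation}\label{eq:resolvent}
R_\beta(-x,x')=\frac{\psi_\beta(x)\psi_\beta(x')}{\sqrt{2\pi}},\qquad
\psi_\beta(x)=\frac{e^{-x^2/4}}{\sqrt{(\beta-1)!}}\int_0^\infty r^{\beta-1}e^{-xr-r^2/2}\,dr.
\end{equation}

\begin{lemma}\label{lem:gram}
Let $E\subset[0,6\sqrt k]$ have Lebesgue measure $|E|\geq c_1\sqrt k$. The Gram determinant of $\psi_k,\ldots,\psi_{2k-1}$ in $L^2(E)$ is at least $e^{-Ck^2}$, where $C$ depends only on $c_1>0$.
\end{lemma}

\begin{proof}
Let $\mathsf V$ be the Vandermonde determinant in $k$ variables. Every measurable set $E'\subset\RR$ of finite measure satisfies
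\begin{equation}\label{eq:vandermonde}
\frac1{k!}\int_{(E')^k}\mathsf V^2\geq e^{-Ck^2}|E'|^{k^2}.
\end{equation}
For an interval this follows by scaling from the value of the Hilbert determinant. The general case follows because $x\mapsto|E'\cap(-\infty,x]|$ is $1$-Lipschitz and sends Lebesgue measure on $E'$ to Lebesgue measure on $[0,|E'|]$.

Let $x_1,\ldots,x_k\in E$. By Andr\'eief's identity, that is, the Cauchy--Binet formula for integrals,
$$
\det\psi_\beta(x_i)=\frac{\prod_ie^{-x_i^2/4}}{k!\prod_\beta\sqrt{(\beta-1)!}}\int_{(0,\infty)^k}\mathsf V(r)\det(e^{-x_ir_l})\prod_lr_l^{k-1}e^{-r_l^2/2}\,dr.
$$
Harish-Chandra's formula \cite{HC57} states that
$$
\det(e^{-x_ir_l})=\frac{\mathsf V(-x)\mathsf V(r)}{\prod_{j<k}j!}\int_{\mathrm U(k)}e^{-\Tr(\operatorname{diag}(x)\,g\operatorname{diag}(r)g^{-1})}\,dg,
$$
where $dg$ is the Haar probability measure. Thus the integrand in $r$ has constant sign, and we get a lower bound by restricting to $r_l\in[\sqrt k,2\sqrt k]$. There the trace is at most $12k^2$, and $\prod_lr_l^{k-1}\geq k^{k(k-1)/2}\geq\prod_{j<k}j!$. Also $\prod_\beta\sqrt{(\beta-1)!}\leq(2k)^{3k^2/4}$. Using \eqref{eq:vandermonde}, we get
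$$
|\det\psi_\beta(x_i)|\geq e^{-Ck^2}k^{-k^2/4}|\mathsf V(x)|.
$$
The Gram determinant equals $\frac1{k!}\int_{E^k}(\det\psi_\beta(x_i))^2\,dx$, so a second application of \eqref{eq:vandermonde} completes the proof.
\end{proof}

\subsection*{A logarithmic gain}
The next lemma does not involve the random walk.

\begin{lemma}\label{lem:energy-lower}
There are $t\geq1$ and $c>0$, depending only on $n$, such that for all large $S$,
$$
\liminf_{L\to\infty}L^{-Q}\mathcal E(T_L)\geq c\log S.
$$
\end{lemma}

\begin{proof}
\emph{Step 1: Fourier decomposition.}
In the coordinates $(a,b,\tilde u)$, where $\tilde u=u-2a\cdot b$, we have
$$
\varrho^{-2Q}=\Bigl(\bigl(|a'-a|^2+|b'-b|^2\bigr)^2+\bigl(\tilde u'-\tilde u+2(a+a')\cdot(b'-b)\bigr)^2\Bigr)^{-n}.
$$
So $T$ commutes with translations in $(b,\tilde u)$. Write the dual variables as $(4\tau\zeta,\tau)$, with $\zeta\in\RR^d$ and $\tau\neq0$. Then $T$ is a direct integral of operators $T_{\zeta,\tau}$ on $L^2(\RR^d,da)$, with Plancherel measure $c|\tau|^d\,d\zeta\,d\tau$. For $\tau,r>0$,
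$$
\int_\RR(r^2+u^2)^{-n}e^{-i\tau u}\,du=c\,\tau^{2n-1}\int_1^\infty e^{-s\tau r}(s^2-1)^{n-1}\,ds.
$$
After a Gaussian integral in $b'-b$, the Fourier transform of $\varrho^{-2Q}$ for $a\neq a'$ and $\tau>0$ becomes
$$
c\,\tau^{2n-1-d/2}\int_1^\infty\exp\Bigl(-s\tau|a-a'|^2-\frac\tau s|a+a'-2\zeta|^2\Bigr)(s^2-1)^{n-1}s^{-d/2}\,ds.
$$
Make the unitary change of variables $x=\sqrt{8\tau}\,(a-\zeta)$, and put $s=(1+q)/(1-q)$. The kernel is now
$$
c\,\tau^n\int_0^1\prod_{i=1}^dM_q(x_i,x'_i)\,q^{n-1}(1-q)^{-n-1}\,dq.
$$
The kernel of $T_{\zeta,\tau}$ is obtained by multiplying this by the cutoffs and the exponential weight, which involve only the first coordinate. Hence $T_{\zeta,\tau}$ is a direct sum of blocks indexed by the products $\mathsf h_{\alpha_2}(x_2)\cdots\mathsf h_{\alpha_d}(x_d)$; when $d=1$ there is a single block, with $|\alpha|=0$. Apart from the cutoffs and the weight, the block with index $\alpha$ has kernel
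\begin{equation}\label{eq:block}
c\,\tau^n\sum_{j\geq0}\binom{n+j}jR_{n+|\alpha|+j}(x_1,x'_1).
\end{equation}

\emph{Step 2: one frequency.}
Let $k_0=\max(8,2n)$. Suppose that $k$ is an integer and that
\begin{equation}\label{eq:range}
k_0\leq k\leq\frac S2,\qquad\frac1{k+1}<\tau\leq\frac1k,\qquad\zeta_1\in[S,3S],\qquad\operatorname{dist}(\zeta_1,4\ZZ)\leq\frac14.
\end{equation}
Put $P=[k,2k]\cap([\frac34,\frac54]+4\ZZ)$ and $E=\sqrt{8\tau}\,P$. The set $E$ satisfies the hypothesis of Lemma~\ref{lem:gram} with an absolute constant $c_1$. If $a_1=\zeta_1-p$ and $a'_1=\zeta_1+p'$ with $p,p'\in P$, then both cutoffs equal $1$. Both points lie in $[0,4S]$, so the weight equals $e^{tp}e^{tp'}$.

Compress a block with $n+|\alpha|\leq k$ to $x_1\in-E$ and $x'_1\in E$, and identify $-E$ with $E$ by reflection. By \eqref{eq:resolvent} and \eqref{eq:block}, we obtain a positive operator on $L^2(E)$ which dominates
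$$
c\,\tau^n\sum_{\beta=k}^{2k-1}(e^{tp}\psi_\beta)\otimes(e^{tp}\psi_\beta),\qquad p=x/\sqrt{8\tau}\geq k.
$$
By Lemma~\ref{lem:gram}, the product of its $k$ largest eigenvalues is at least $(c\tau^ne^{2tk})^ke^{-Ck^2}$. Fix $t$, depending only on $n$, so that this is at least $e^{k^2}$. There are at least $ck^{d-1}$ such blocks. Therefore, under \eqref{eq:range},
\begin{equation}\label{eq:fiber}
\mathcal E(T_{\zeta,\tau})\geq ck^{d+1}\geq c\,\tau^{-d-1}.
\end{equation}

\emph{Step 3: summing over frequencies.}
Fix $S$, and put $\mathsf A=\log(I+T^*T)\geq0$. We claim that
\begin{equation}\label{eq:szego}
\mathcal E(T_L)=\Tr(1_{B_L}\mathsf A1_{B_L})+o(L^Q)\qquad(L\to\infty).
\end{equation}
This is the usual Szeg\H{o} limit argument. The kernel of $T$ is dominated by a bounded integrable function of $\xi^{-1}\eta$. For $j\geq1$, the difference between $\Tr(1_{B_L}(T^*T)^j1_{B_L})$ and $\Tr(T_L^*T_L)^j$ is an integral over closed chains of $2j$ points which start in $B_L$ and leave it. Since $|B_L\setminus B_{L-r}|=o(L^Q)$ for each fixed $r$, dominated convergence shows that this difference is $o(L^Q)$. Now approximate $\log(1+x)/x$ by a polynomial, within $\eps$ on $[0,\|T\|^2]$. This changes each of the two traces in \eqref{eq:szego} by at most $\eps\Tr(1_{B_L}T^*T1_{B_L})=O(\eps L^Q)$, which proves the claim.

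Let $K$ be a translate of the cube $[0,8S)^d$ by an element of $(8S\ZZ)^d$, and let $K'$ be a bounded measurable set in the variables $(b,\tilde u)$. Translating $\zeta$ by an element of $(8S\ZZ)^d$ conjugates $T_{\zeta,\tau}$ by the same translation of $a$. Plancherel's theorem and unfolding give
$$
\begin{aligned}
\Tr(1_{K\times K'}\mathsf A1_{K\times K'})
&=c|K'|\int_\RR\int_{\RR^d}\Tr\bigl(1_K\log(I+T_{\zeta,\tau}^*T_{\zeta,\tau})1_K\bigr)|\tau|^d\,d\zeta\,d\tau\\
&=c|K'|\int_\RR\int_{[0,8S)^d}\mathcal E(T_{\zeta,\tau})\,|\tau|^d\,d\zeta\,d\tau.
\end{aligned}
$$
For large $S$, the conditions on $\zeta$ in \eqref{eq:range} hold on a proportion of the cube which is bounded below. By \eqref{eq:fiber}, the last expression is at least
$$
c|K||K'|\int_{2/S}^{1/k_0}\frac{d\tau}\tau\geq c|K||K'|\log S.
$$
Finally, $B_L$ contains the set $\{|a|,|b|\leq L/2,\ |\tilde u|\leq L^2/4\}$. For large $L$, it therefore contains disjoint sets of the form $K\times K'$ with total volume at least $cL^Q$. Together with \eqref{eq:szego}, this proves the lemma.
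\end{proof}

\begin{proposition}\label{prop:critical}
If $X=\HH^n_\CC$, $n\geq2$, and $\delta=2n$, then $J$ is not a positive multiple of $\mathcal B$.
\end{proposition}

\begin{proof}
Otherwise Lemmas~\ref{lem:energy-upper} and~\ref{lem:energy-lower} would give $c\log S\leq C_t$ for a fixed $t$ and all large $S$.
\end{proof}

\begin{remark}\label{rem:limit}
The contradiction comes from the divergence of $\int d\tau/|\tau|$ at the origin of the one-dimensional dual of the center of $N$. For quaternionic and octonionic hyperbolic spaces the center has dimension $3$ or $7$, and the corresponding integral converges. This argument therefore gives no conclusion for their lattices.
\end{remark}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
To prove that $h<\delta\ell$, we first reduce to the case of a Zariski dense limit set. Let $\mathsf H$ be the identity component, as a Lie group, of the Zariski closure of $\Gamma$. It contains a finite-index subgroup of $\Gamma$, so it fixes no point of $\overline X$. By Chen--Greenberg \cite[Section~4.4]{CG74}, such a connected group preserves a totally geodesic subspace $Y$ of dimension at least two and acts transitively on $\partial Y$. Then $\partial Y$ is the limit set of $\mathsf H$. Since $\Gamma$ normalizes $\mathsf H$, it preserves $Y$. The Zariski closure of $\Lambda$ is $\mathsf H$-invariant, so it equals $\partial Y$.

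The space $Y$ is a real or complex hyperbolic space, up to scaling, and $\Gamma$ acts on it properly, with finite kernel. Moving $o$ into $Y$, dividing by this kernel and rescaling the metric change neither $h$ nor $\delta\ell$. So we may assume that $Y=X$, where a complex geodesic is regarded as $\HH^2_\RR$.

Suppose that $h\geq\delta\ell$. By Proposition~\ref{prop:identify}, $J$ is a positive multiple of $\mathcal B$. If $\delta<\dim_\RR X$, this contradicts Proposition~\ref{prop:subcritical}. Otherwise, since $\delta\leq Q$, we have $X=\HH^n_\CC$ and $\delta=2n$, which contradicts Proposition~\ref{prop:critical}. Hence $h<\delta\ell$.

Return to the original space $X$. Choose $\eps>0$ with $h+\eps<\delta(\ell-3\eps)$, and put
$$
A_k=\{x:\mu^{*k}(x)\geq e^{-(h+\eps)k},\ |x|\geq(\ell-\eps)k\},\qquad
\Omega=\limsup_{k\to\infty}\bigcup_{x\in A_k}\mathcal O_{\eps k}(x).
$$
By the Shannon theorem for random walks \cite{KV83} and the subadditive ergodic theorem, almost surely $w_k\in A_k$ for all large $k$. By Lemma~\ref{lem:tails}, the Markov property and the Borel--Cantelli lemma, almost surely $\eta\in\mathcal O_{\eps k}(w_k)$ for all large $k$. Thus $\nu(\Omega)=1$.

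Let $\sigma'$ be any $\Gamma$-conformal measure. Its dimension is at least $\delta$, and $\#A_k\leq e^{(h+\eps)k}$. By \eqref{eq:shadow}, the $k$th union above has $\sigma'$-measure at most $e^{(h+\eps)k-\delta(\ell-3\eps)k}$. This is summable, so $\sigma'(\Omega)=0$ and $\nu\perp\sigma'$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:real} and~\ref{cor:complex}]
A lattice is discrete and non-elementary, and $\lambda$ is a conformal measure for it. Both statements are therefore cases of Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dimension}]
For $x\in A_k$, the shadow $\mathcal O_{\eps k}(x)$ has diameter at most $Ce^{-(\ell-2\eps)k}$ in the visual metric $e^{-(\xi\mid\eta)_o}$. Hence the set $\Omega$ has Hausdorff dimension at most $(h+\eps)/(\ell-2\eps)<\delta$.
\end{proof}

\end{document}
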